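\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\emax}{e_{\max}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}

\begin{document}

\title{Traffic flow through a bifurcation:\\ ergodic vehicle types and rate of convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a follow-the-leader model with random vehicle types on a road which splits into several branches. Cardaliaguet and Forcadel proved its convergence to a flux-limited Hamilton-Jacobi equation for finitely many independent types, under a structural restriction on slow vehicles near the junction. We prove convergence for any stationary ergodic sequence of types, in an arbitrary type space, and without this restriction. For finitely many independent types we obtain the rate $\ep^{1/2}|\log\ep|^{3/2}$ and show that the exponent $1/2$ is optimal. The flux limiter is given by the time needed to discharge a queue, which is exactly superadditive and almost additive.
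\end{abstract}

\paragraph{AMS Classification:} 35B27, 35F21, 35R60, 60K35, 76A30.

\paragraph{Keywords:} follow-the-leader models, flux limiter, quantitative stochastic homogenization.

\tableofcontents

\section*{Introduction}

This paper deals with the large scale behavior of vehicles which arrive on one road and leave on one of $K\ge1$ roads. When $K=1$ the junction is a local perturbation, such as a speed bump. On each road the expected limit is the Lighthill-Whitham-Richards model, written as a Hamilton-Jacobi equation for the vehicle count. At the junction one expects a flux-limited condition in the sense of Imbert and Monneau \cite{IM}. We ask for which streams of vehicles this description is valid, and how accurate it is.

Junction conditions were derived from deterministic follow-the-leader models in \cite{FSZ} for a local perturbation, and in \cite{FS} for a bifurcation with periodic routing. Random types on a single road were treated in \cite{CF1}. The closest work to ours is that of Cardaliaguet and Forcadel \cite{CF}, who introduced the random bifurcation model studied here and proved its almost sure convergence, without a rate. Later contributions concern a merge regulated by a traffic light \cite{C}, and $L^1$ convergence and stability for models leading to $(A,B)$-connections \cite{ACC}. Hamilton-Jacobi equations on a junction with randomness in space, rather than in the vehicles, are studied in \cite{FFI}. To our knowledge, neither general ergodic types nor error estimates have been obtained for the model of \cite{CF}.

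\paragraph*{The discrete model.}
Vehicle $i\in\Z$ has a type $Z_i$, which determines its driving law and its exit road $T_i$. Its position solves
\be\label{ode}
\dot U_i=V_{Z_i}(U_{i+1}-U_i,\,U_{\ell_i}-U_i,\,U_i),\qquad \ell_i=\min\{j>i:\ T_j=T_i\}.
\ee
It reacts to vehicle $i+1$ upstream of the junction, to vehicle $\ell_i$ downstream, and to both in between.

\paragraph*{The results.}
We improve \cite[Theorem 1.1]{CF} in three ways.
\begin{itemize}
\item The types need only be stationary and ergodic, and may range over any measurable space (Theorem \ref{thm.erg}). This allows for platoons, Markovian or periodic routing, and long-range correlations. The proof in \cite{CF} uses independence, through a concentration inequality.
\item We remove the conditions $(H_5)$(i)--(ii) of \cite{CF} on slow vehicles in the junction; whether $(H_5)$ can be relaxed is left open there. The safety distance may also depend on the type.
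\item For finitely many independent types the error is $O(\ep^{1/2}|\log \ep|^{3/2})$ with high probability, simultaneously for all initial data (Theorem \ref{thm.rate}). The exponent $1/2$ is sharp (Proposition \ref{prop.sharp}).
\end{itemize}
As in \cite{CF}, the velocity laws are concave outside the junction. We do not know whether the logarithmic factor can be removed.

\paragraph*{Strategy of the proof.}
Pack the vehicles $i\le n$ just before the junction, remove the others, and let $\tau(m,n)$ be the time at which vehicle $m$ reaches the initial position of vehicle $n$. By comparison $\tau$ is superadditive, and Kingman's theorem defines a discharge rate $\lambda$. The flux limiter is $-\lambda$. This definition is borrowed from Sepp\"al\"ainen's work \cite{S} on the exclusion process with a slow bond; see also \cite{B}.

For the exclusion process, the hydrodynamic limit follows from the envelope property: a minimum of solutions is a solution. This fails for \eqref{ode}, and our main task is to find a substitute. On a homogeneous road we use a soft minimum of Hopf-Cole type. Near the junction, where neither concavity nor translation invariance is available, we dilate the discharging queue into a subsolution which is strict outside the junction, and we glue it to subsolutions on the roads (Lemma \ref{lem.glue}). Over a time $S$ this costs $O(\sqrt S)$, and it needs no lower bound on the speeds.

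The gluing lemma is used twice. First it shows that $\tau$ is almost additive; here we also use the stationary profiles of \cite{CF1,CF}, and the idea from \cite{CF} of comparing the state at a later time with a shifted profile. Then it bounds an arbitrary solution from below by a formula of Lax-Oleinik type. The bound from above comes from a microscopic version of the moving observer inequality of kinematic wave theory \cite{D}.

\subsection*{Plan of the paper}
Section \ref{sec.main} contains the assumptions and the results. Section \ref{sec.prop} collects estimates valid for all solutions. The discharge time is studied in Section \ref{sec.tau}, and the theorems are proved in Section \ref{sec.hom}. Two lemmas of convex analysis are proved in the Appendix.

The letter $C$, and the constants implicit in $O(\cdot)$, depend only on the model (the velocity law and the law of the types) unless otherwise stated.

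\section{The main results}\label{sec.main}

\subsection{Setting and assumptions}

Let $(Z_i)_{i\in\Z}$ be a stationary ergodic sequence in a measurable space $\mathcal Z$. Let $T:\mathcal Z\to\{1,\dots,K\}$ be measurable and $T_i=T(Z_i)$. We set $\mathcal Z^0=\mathcal Z$, $\mathcal Z^k=T^{-1}(k)$ for $k\geq1$, and
$$
I^k=\{i\in\Z:\ Z_i\in\mathcal Z^k\},\qquad \pi^k=\P[Z_0\in\mathcal Z^k],\qquad 0\le k\le K .
$$
We assume $\pi^k>0$, so that almost surely each $I^k$ is unbounded in both directions. When $k$ is fixed, $i^+$ is the successor of $i$ in $I^k$: it is $i+1$ if $k=0$ and $\ell_i$ otherwise. The assumptions on $V$ are the following.
\begin{itemize}
\item[$(A_1)$] $V_z(e_1,e_2,x)\in[0,v_{\max}]$ is measurable in $z$, Lipschitz continuous on $\R^3$ uniformly in $z$, and nondecreasing in $e_1$ and $e_2$.
\item[$(A_2)$] There are constants $0<R_2<R_1<R_0$ and $0<\Delta_{\min}<\emax$, and a measurable map $z\mapsto\Delta_z\in[\Delta_{\min},\emax]$, such that $V_z(e_1,e_2,x)=V_z(e_1\wedge \emax,e_2\wedge \emax,x)$ and
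$$
V_z(e_1,e_2,x)=0\quad\text{if }(e_1\le\Delta_z,\ x\le-R_2)\text{ or }(e_2\le\Delta_z,\ x\ge-R_1).
$$
\item[$(A_3)$] $V_z(e_1,e_2,x)=V^0_z(e_1)$ for $x\le-R_0$, and $V_z(e_1,e_2,x)=V^{T(z)}_z(e_2)$ for $x\ge0$. For $z\in\mathcal Z^k$, the map $V^k_z$ is concave on $[\Delta_z,+\infty)$.
\item[$(A_4)$] $v_{\min}:=\inf_{z,x}V_z(\emax,\emax,x)>0$.
\end{itemize}
We write $V_i$, $V^k_i$, $\Delta_i$ for $V_{Z_i}$, $V^k_{Z_i}$, $\Delta_{Z_i}$, and we set $R=R_0+\emax$.

The hypotheses of \cite{CF} imply $(A_1)$--$(A_4)$ with $\Delta_z=\Delta_{\min}$ (a law given for $e_1,e_2\ge0$ is extended by taking positive parts). All that remains of their condition $(H_5)$ is $(A_4)$, which says that an isolated vehicle can cross the junction. Our assumptions are preserved if $V$ is multiplied by a Lipschitz factor $\varphi(x)\in(0,1]$ equal to $1$ outside $(-R_0,0)$. By contrast, for the speed bump law $\varphi(x)V^0_z(e)$ on a single road, $(H_5)$ forces $\varphi\equiv1$.

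A configuration $(U_i)_{i\in\Z}$ is \emph{admissible} if, for all $i$,
\be\label{adm}
U_{i+1}<-R_2\ \Rightarrow\ U_i\le U_{i+1}-\Delta_i,\qquad\qquad U_i>-R_1\ \Rightarrow\ U_{\ell_i}\ge U_i+\Delta_i .
\ee
This is implied by the compatibility condition of \cite{CF}. An \emph{initial configuration} is a real-valued admissible configuration such that $U_i\le0$ if and only if $i\le0$. It may depend on the types. For the corresponding solution of \eqref{ode}, the vehicle counts and their rescalings are, as in \cite{CF},
\be\label{count}
N^k(x,t)=\frac1{\pi^k}\sum_{i\in I^k}\big(\1_{\{U_i(t)>x\}}-\1_{\{i>0\}}\big),\qquad \nu^\ep(x,k,t)=\ep N^k(x/\ep,t/\ep).
\ee

\subsection{The effective fluxes and the limit problem}

Let $\bar v^k$ be the essential infimum of $V^k_{Z_0}(\emax)$ on $\{Z_0\in\mathcal Z^k\}$. Removing a null set of types, we assume that $V_z^k(\emax)\ge\bar v^k$ on $\mathcal Z^k$ and, if $\mathcal Z$ is finite, that every type has positive probability. For $z\in\mathcal Z^k$ and $0\le v\le V^k_z(\emax)$ let
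$$
G^k_z(v)=\min\{e\ge\Delta_z:\ V^k_z(e)=v\}\in[\Delta_z,\emax].
$$
This map is continuous, increasing and convex, and $G^k_z(0)=\Delta_z$. Set $G^k_z=0$ for $z\notin\mathcal Z^k$, and $g^k(v)=\E[G^k_{Z_0}(v)]$ for $v\in[0,\bar v^k]$. Let $w^k$ be the inverse of $g^k$, extended by $\bar v^k$ on $[g^k(\bar v^k),+\infty)$. The effective flux is
$$
f^k(\rho)=\rho\,w^k(1/\rho),\qquad 0\le\rho\le\rho^k_*:=1/g^k(0).
$$
It is concave and Lipschitz continuous, and it vanishes at both endpoints. Let $c_0$ be a common Lipschitz constant of the $f^k$. We set $q^k=\max f^k$ and $q=\min_kq^k$, and we fix $v^k\in(0,\bar v^k]$ with $q^k=v^k/g^k(v^k)$. The Hamiltonians are $H^k(p)=-f^k(-p)$ on $[-\rho^k_*,0]$ and $H^k=0$ elsewhere. They coincide with those of \cite{CF}.

The junction $\mathcal R$ consists of the branches $\mathcal R^0=(-\infty,0]\times\{0\}$ and $\mathcal R^k=[0,+\infty)\times\{k\}$, glued at the vertex $x=0$. The limit problem is
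\be\label{HJ}
\begin{cases}
\partial_t\nu+H^k(\partial_x\nu)=0&\text{on }\mathcal R^k,\ x\ne0,\\
\partial_t\nu+\max\{\bar A,H^{0,+}(\partial_0\nu),H^{1,-}(\partial_1\nu),\dots,H^{K,-}(\partial_K\nu)\}=0&\text{at }x=0,\\
\nu(\cdot,\cdot,0)=\nu_0 .
\end{cases}
\ee
Here $\partial_k$ is the $x$-derivative on $\mathcal R^k$, and $H^{k,+}$, $H^{k,-}$ are the largest nondecreasing and nonincreasing minorants of $H^k$. Viscosity solutions are understood as in \cite{IM,CF}, with continuous test functions which are $C^1$ on each branch.

Let $\mathcal L$ be the set of Lipschitz functions on $\mathcal R$ with slope in $[-\rho^k_*,0]$ on $\mathcal R^k$. For $\nu_0\in\mathcal L$ and $\bar A\in[-q,0)$, problem \eqref{HJ} has a unique Lipschitz viscosity solution which stays in $\mathcal L$ (Lemma \ref{lem.rep}). We call it \emph{the} solution.

\subsection{Statement of the results}

We allow vehicles to sit at $+\infty$ for all time; by $(A_2)$, equation \eqref{ode} still makes sense for the others. Let $J^n$ be the solution with
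$$
J^n_i\equiv+\infty\quad(i>n),\qquad J^n_i(0)=-R-\sum_{j=i}^{n-1}\Delta_j\quad(i\le n).
$$
The \emph{discharge time} $\tau$ and the \emph{discharge rate} $\lambda$ are defined by
\be\label{deftau}
\tau(m,n)=\sup\{t\ge0:\ J^n_m(t)\le-R\}\quad(m\le n),\qquad \frac1\lambda=\sup_{n\ge1}\frac{\E[\tau(0,n)]}n .
\ee

\begin{Theorem}\label{thm.erg}
Assume $(A_1)$--$(A_4)$ and let $(Z_i)$ be stationary and ergodic. Then $0<\lambda\le q$, and the following holds on an event of probability one. For every family of initial configurations, indexed by $\ep$, such that $\nu^\ep(\cdot,\cdot,0)$ converges locally uniformly on $\mathcal R$ to some $\nu_0$, we have $\nu_0\in\mathcal L$, and $\nu^\ep$ converges locally uniformly on $\mathcal R\times[0,+\infty)$ to the solution $\nu$ of \eqref{HJ} with $\bar A=-\lambda$.
\end{Theorem}

\begin{Theorem}\label{thm.rate}
Assume moreover that $\mathcal Z$ is finite and that the $Z_i$ are independent. Set $r_0=2+c_0+v_{\max}$. For $r\ge1$ and $\beta>0$ there is a constant $C_{r,\beta}$ with the following property. For each $\ep\in(0,1/2]$, with probability at least $1-\ep^\beta$,
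$$
\sup_{|x|\le r,\ t\le r}|\nu^\ep-\nu|\le C\sup_{|x|\le r_0r}|\nu^\ep(\cdot,\cdot,0)-\nu_0|+C_{r,\beta}\,\ep^{1/2}|\log\ep|^{3/2}
$$
for all initial configurations and all $\nu_0\in\mathcal L$, the suprema being taken over all branches. In addition,
\be\label{bias}
0\le\frac1\lambda-\frac{\E[\tau(0,n)]}{n}\le\frac C{\sqrt n}\qquad\text{for all }n\ge1 .
\ee
\end{Theorem}

\begin{Proposition}\label{prop.sharp}
In the setting of Theorem \ref{thm.rate}, let $K\ge2$. There are an initial configuration and $\nu_0\in\mathcal L$ such that $\sup|\nu^\ep(\cdot,\cdot,0)-\nu_0|\le C\ep$, while $\ep^{-1/2}\big(\nu^\ep(0,1,1)-\nu^\ep(0,0,1)\big)$ converges in law to a nondegenerate Gaussian variable. As $\nu(0,1,1)=\nu(0,0,1)$, the error is not $o(\ep^{1/2})$ in probability.
\end{Proposition}

\section{Properties of the discrete model}\label{sec.prop}

\subsection{Ordering and comparison}

A \emph{trajectory} is either identically $+\infty$, or a Lipschitz function of time with derivative in $[0,v_{\max}]$. Differential equations and inequalities are imposed only on finite trajectories, for almost every time. System \eqref{ode} is well posed, by the Cauchy-Lipschitz theorem for $U-U(0)$ in $\ell^\infty$. A \emph{subsolution} is a family of trajectories satisfying \eqref{ode} with $\le$. A \emph{$k$-subsolution} is a family of trajectories $(Y_i)_{i\in I^k}$ such that
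$$
Y_{i^+}\ge Y_i+\Delta_i,\qquad \dot Y_i\le V^k_i(Y_{i^+}-Y_i).
$$
It lives on the whole line and ignores the junction. An \emph{upper set} of $I^k$ is a subset which contains $i^+$ whenever it contains $i$.

\begin{Lemma}\label{lem.order}
A solution which is admissible at time $0$ remains admissible. In an admissible configuration:
\begin{itemize}
\item[(i)] $\{i\in I^k: U_i>x\}$ is an upper set if $k=0$ and $x<-R_2$, or if $k\ge1$ and $x\ge-R_1$;
\item[(ii)] for $i\in I^k$, $U_{i^+}\ge U_i+\Delta_i$ if $k=0$ and $U_i\le-R$, or if $k\ge1$ and $U_i\ge0$;
\item[(iii)] an interval of length $l$ contains at most $C(1+l)$ vehicles.
\end{itemize}
In particular, the counts \eqref{count} satisfy
\be\label{lip}
|N^k(x,t)-N^k(y,s)|\le C(1+|x-y|+|t-s|),\qquad N^k(0,0)=0 .
\ee
\end{Lemma}

\begin{proof}
Suppose $U_{i+1}(t)<-R_2$ and let $x=U_{i+1}(t)-\Delta_i$. Then $U_i(0)\le x$. By $(A_2)$, during $[0,t]$ vehicle $i$ has zero speed whenever it lies in $(x,x+\Delta_i)$. Hence $U_i(t)\le x$. Similarly, let $x=\max\{-R_1,U_{\ell_i}(t)-\Delta_i\}$. Then $U_i(0)\le x$, and during $[0,t]$ the speed of $i$ vanishes whenever $U_i>x$. So $U_i(t)\le x$, and \eqref{adm} is preserved.

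Claims (i) and (ii) follow from \eqref{adm} and $R-R_2\ge\emax$. The vehicles in $(-\infty,-R_2)$ are $\Delta_{\min}$-separated, and so are those in $(-R_1,+\infty)$ with a given exit road. These intervals cover $\R$, which gives (iii). Since speeds are bounded, \eqref{lip} follows.
\end{proof}

\begin{Lemma}[Comparison]\label{lem.comp}
Let $U$ be a solution, $m\in\Z$ and $t_0\geq0$. Below, all hypotheses and conclusions concern labels $i\ge m$ and times $t\in[0,t_0]$.
\begin{itemize}
\item[(i)] If $W$ is a subsolution and $W_i(0)\le U_i(0)$, then $W_i\le U_i$.
\item[(ii)] Let $Y$ be a $0$-subsolution. Assume that $Y_i(0)\wedge(-R)\le U_i(0)$, and that $Y_i(t)>-R-\emax$ implies $U_i(t)\ge-R$. Then $Y_i\wedge(-R)\le U_i$.
\item[(iii)] Let $Y$ be a $k$-subsolution, $k\ge1$. Assume that $Y_i(0)\le U_i(0)\vee0$, and that $Y_i(t)>0$ implies $U_i(t)>0$. Then $Y_i\le U_i\vee0$.
\end{itemize}
\end{Lemma}

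\begin{proof}
In each case let $\zeta_i$ be the positive part of the left side minus the right side of the conclusion, with $\zeta_i=0$ if $U_i=+\infty$. Then $\zeta(t)=\sup_i\zeta_i(t)\le v_{\max}t$. By Gronwall's lemma it is enough to show that $\dot\zeta_i\le C\zeta$ a.e.\ on $\{\zeta_i>0\}$.

In case (i), on this set $|W_i-U_i|\le\zeta$ and $W_j-W_i\le U_j-U_i+\zeta$ for $j>i$, so $(A_1)$ applies. In case (ii), $\zeta_i>0$ gives $U_i<-R$, hence $Y_i\le-R-\emax$, and therefore $(Y_{i+1}-Y_i)\wedge\emax\le U_{i+1}-U_i+\zeta$. In case (iii), $\zeta_i>0$ implies that $Y_i,Y_{i^+},U_i,U_{i^+}$ are positive, and $Y_{i^+}-Y_i\le U_{i^+}-U_i+\zeta$. In the last two cases $\dot U_i=V^k_i(U_{i^+}-U_i)$, and $(A_1)$--$(A_2)$ conclude the proof.
\end{proof}

\subsection{The flow past a moving observer}

For $t\ge0$ define
\be\label{defD}
D^k(x,t)=\max_{0\le\rho\le\rho^k_*}\{tf^k(\rho)-\rho x\},\qquad \Lambda^k(c)=D^k(c,1).
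\ee
In the limit model, $\Lambda^k(c)$ is the largest rate at which traffic can overtake an observer with speed $c$. The function $\Lambda^k$ is Lipschitz continuous, vanishes on $[\bar v^k,+\infty)$, and $\Lambda^k(0)=q^k$. To obtain a microscopic bound we count the vehicles with weights, given by the next lemma. It is proved in Appendix \ref{app.gauge}.

\begin{Lemma}\label{lem.gauge}
Let $c\in[-c_0,\bar v^k)$ and $\delta\in(0,1/2]$. There are a number $d\in(0,\Lambda^k(c)+\delta]$ and bounded measurable functions $a$ and $b\ge0$, vanishing outside $\mathcal Z^k$, such that $\E[a(Z_0)]=0$, $\E[b(Z_0)]=1$ and
\be\label{gauge}
b(z)\big(V^k_z(e)-c\big)\le d\,\big(e-a(z)\big)\qquad\text{for }z\in\mathcal Z^k,\ e\ge\Delta_z .
\ee
If $\mathcal Z$ is finite, then $|a|+|b|\le C$ independently of $c$ and $\delta$.
\end{Lemma}

For a finite family $\mathcal F$ of bounded measurable functions on $\mathcal Z$, let
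$$
\Xi_{\mathcal F}(m,n)=\max_{F\in\mathcal F}\ \max_{m\le i\le j\le n}\Big|\sum_{l=i}^j\big(F(Z_l)-\E[F(Z_0)]\big)\Big| .
$$
By Birkhoff's theorem, $\Xi_{\mathcal F}(-S,S)=o(S)$ almost surely as $S\to\infty$.

\begin{Lemma}\label{lem.obs}
Let $a,b,d$ be as in Lemma \ref{lem.gauge}, with $|a|\le B$ for some $B\ge1$. Let $m\le n$ and $L\ge1$ satisfy $\Xi_{\{a,b,\1_{\mathcal Z^k}\}}(m,n)\le L$. Let $\xi$ be affine on $[s,t]$ with slope $c$, and with values in $(-\infty,-R]$ if $k=0$, in $[0,+\infty)$ if $k\ge1$. If an admissible solution satisfies $U_i(s)\le\xi(s)$ and $U_i(t)\ge\xi(t)$ for all $i\in I^k\cap[m,n]$, then
$$
n-m\le d\,(t-s)(1+CB^2/L)+CL .
$$
\end{Lemma}

\begin{proof}
Let $Q=[-4L,-L]$ if $k=0$ and $Q=[L,4L]$ otherwise. Take a smooth nondecreasing $\chi$ which goes from $0$ to $1$ within the middle third of $Q$, with $|\chi''|\le C/L^2$. Write $a_i=a(Z_i)$, $b_i=b(Z_i)$ and
$$
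u_i=U_i-\xi-\sum_{j=m}^{i-1}a_j .
$$
For $i\in I^k\cap[m,n]$, the sums in $u_i$ and $u_{i^+}$ are bounded by $L$ and differ by $a_i$. We claim that
\be\label{tele}
b_i\frac d{dt}\chi(u_i)\le d\,\Big(\chi(u_{i^+})-\chi(u_i)+\frac{CB^2}{L^2}\1_{\{U_i-\xi\in Q\}}\Big).
\ee
If $U_i-\xi$ is to the left of $Q$, then $\chi(u_i)=\chi'(u_i)=0$. If it is to the right of $Q$, so is $U_{i^+}-\xi$ by Lemma \ref{lem.order}(i), and both sides vanish. If it belongs to $Q$, then $h=(U_{i^+}-U_i)\wedge\emax\ge\Delta_i$, and \eqref{gauge} gives $b_i\dot u_i\le d\,(h-a_i)$. By Taylor's formula,
$$
\chi'(u_i)(h-a_i)\le\chi(u_i+h-a_i)-\chi(u_i)+CB^2/L^2 .
$$
As $u_i+h-a_i\le u_{i^+}$, this proves \eqref{tele}.

Sum \eqref{tele} over $i\in I^k\cap[m,n]$. The differences telescope and at most $CL$ indicators are nonzero, so
$$
\sum_ib_i\big(\chi(u_i(t))-\chi(u_i(s))\big)\le d\,(t-s)(1+CB^2/L).
$$
The factor of $b_i$ equals $1$, except possibly for the vehicles within distance $4L$ of the observer at time $s$ (if $k=0$) or at time $t$ (if $k\ge1$). These are at most $CL$ consecutive elements of $I^k\cap[m,n]$. By the bound on $\Xi$, they span at most $CL$ labels and have total weight at most $CL$. Finally $\sum_ib_i\ge n-m-L$.
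\end{proof}

For each $(k,c,\delta)$ we fix one choice of $(a,b,d)$. We shall use two families of functions.
\begin{itemize}
\item $\mathcal F_\delta$ contains, for every $k$, the functions $\1_{\mathcal Z^k}$ and $z\mapsto G^k_z(v^k)$, and the functions $a,b$ for $c=0$.
\item $\mathcal F'_\delta$ contains in addition the functions $a,b$ for all $c\in\delta\Z\cap[-c_0,\bar v^k)$, and $z\mapsto G^k_z(w^k(1/\rho))$ for $\rho$ in the grid $\mathcal P^k_\delta=\{j\rho^k_*/M:\ 1\le j\le M\}$, where $M=\lceil1/\delta\rceil$.
\end{itemize}
Their cardinalities are at most $C$ and $C/\delta$. Let $B_\delta\ge1$ bound all the functions in $\mathcal F'_\delta$. If $\mathcal Z$ is finite, we take $B_\delta\le C$.

\section{The discharge time}\label{sec.tau}

\subsection{Superadditivity}

\begin{Lemma}\label{lem.super}
The time $\tau(m,n)$ is a function of $(Z_m,\dots,Z_n)$, and this function depends only on $n-m$. For $m\le n\le p$,
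$$
\frac{\Delta_{\min}}{v_{\max}}(n-m)\le\tau(m,n)\le\frac{\emax}{v_{\min}}(n-m),\qquad \tau(m,p)\ge\tau(m,n)+\tau(n,p).
$$
\end{Lemma}

\begin{proof}
The equations for $J^n_m,\dots,J^n_n$ form a closed system, which gives the first claim. The lower bound is clear. By $(A_4)$, the family equal to $-R-(n-i)\emax+v_{\min}t$ for $i\le n$, and to $+\infty$ for $i>n$, is a subsolution. It stays below $J^n$, which gives the upper bound and shows that $J^n_i(t)\to+\infty$.

At time $\bar t=\tau(n,p)$ we have $J^p_n(\bar t)=-R$. Since $J^p$ is admissible, $J^p(\bar t)\le J^n(0)$. Hence $J^p_m(\bar t+\tau(m,n))\le J^n_m(\tau(m,n))=-R$.
\end{proof}

\subsection{Gluing a queue to the roads}

The next lemma says that the junction works at the pace of a discharging queue, provided that each road, taken alone, could go slightly faster.

\begin{Lemma}\label{lem.glue}
Let $L$ be larger than a suitable constant, and $\eta=(1+\emax)^2/(\Delta_{\min}L)$. Given $m\le n$ and $\sigma\ge0$, set
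$$
t_i=\sigma+(1+\eta)\tau(i,n)\quad(m\le i\le n),\qquad t_i=0\quad(i>n).
$$
For $0\le k\le K$, let $Y^k$ be a $k$-subsolution such that
\be\label{ahead}
Y^k_i(t_i)\ge2L\qquad\text{for all }i\in I^k,\ i\ge m .
\ee
Let $U$ be a solution with $U_i(0)\ge Y^0_i(0)\wedge(-R)$ for $m\le i\le n$, and $U_i(0)\ge Y^{T_i}_i(0)$ for $i>n$. Then $U_m(t_m)\ge-R-1$.
\end{Lemma}

\begin{proof}
We require $L\ge(1+\emax)^2$ and $\eta\emax\le1$.

\emph{Step 1: a smooth minimum.} Let
$$
\mu(x,y)=x\quad\text{if }x\le y,\qquad \mu(x,y)=y+L\big(1-e^{-(x-y)/L}\big)\quad\text{if }x\ge y,
$$
with $\mu(+\infty,y)=y+L$ and $\mu(x,+\infty)=x$. The map $\mu$ is nondecreasing in both variables, and $x\wedge y\le\mu(x,y)\le x\wedge(y+L)$. On $\R^2$ it is $C^1$ with gradient $(\kappa,1-\kappa)$, where $\kappa=\kappa(x-y)=e^{-(x-y)_+/L}$. We claim that, for $h,h'\in[0,\emax]$,
\be\label{mu}
\mu(x+h+\eta\Delta_{\min},\,y+h')-\mu(x,y)\ge\kappa h+(1-\kappa)h' .
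\ee
Indeed, let $u=h+\eta\Delta_{\min}-h'$, so that $|u|\le1+\emax\le L$. The left side equals $h'+\int_0^u\kappa(x-y+s)\,ds$. For $|s|\le L$ we have $|\kappa(x-y+s)-\kappa|\le\kappa(e^{|s|/L}-1)\le2\kappa|s|/L$. So the left side is at least $h'+\kappa u-\kappa u^2/L$, and $u^2/L\le\eta\Delta_{\min}$.

\emph{Step 2: the construction.} Let $\Phi(x)=x+\eta x_+-\eta(-R_0-x)_+$. This map is the identity on $[-R_0,0]$ and has slope $1+\eta$ elsewhere. For $i\ge m$ set
$$
J_i(t)=J^n_i\Big(\frac{(t-\sigma)_+}{1+\eta}\Big),\qquad \tilde J_i=\Phi(J_i),\qquad \tilde Y^k_i=Y^k_i-L .
$$
Then
\be\label{tildeJ}
\frac d{dt}\tilde J_i\le V_i(J_{i+1}-J_i,J_{\ell_i}-J_i,J_i).
\ee
For $i\le n$ we have $J_i(t_i)=-R$, and $J_i(t)>-R$ exactly when $t>t_i$. Define
$$
W_i=\mu(\tilde J_i,\tilde Y^0_i)\quad\text{for }t<t_i,\qquad W_i=\mu(\tilde J_i,\tilde Y^{T_i}_i)\quad\text{for }t\ge t_i .
$$
By \eqref{ahead}, $\tilde Y^0_i$ and $\tilde Y^{T_i}_i$ are at least $\emax$ for $t\ge t_i$. So, for $i\le n$, both formulas give $\Phi(-R)$ at $t=t_i$, and $W_i$ is a trajectory. Moreover,
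\be\label{mid}
\text{for }t\ge t_i:\qquad W_i\ge\tilde J_i\wedge\emax,\quad\text{and}\quad W_i=\tilde J_i\ \text{ if }J_i\le0 .
\ee
We have $W_i(0)\le Y_i^0(0)\wedge(-R)$ for $i\le n$, and $W_i=Y^{T_i}_i$ for $i>n$. Thus $W(0)\le U(0)$. If $W$ is a subsolution, Lemma \ref{lem.comp}(i) gives $U_m(t_m)\ge\Phi(-R)=-R-\eta\emax$, as required. For $i>n$ the subsolution inequality holds because $W_i=Y_i^{T_i}>0$ and $W_{\ell_i}=Y^{T_i}_{\ell_i}$. It remains to check it for $i\le n$.

\emph{Step 3: the case $-R<J_i\le0$.} Here $W_i=\tilde J_i\le0$, and $V_i(\cdot,\cdot,\tilde J_i)=V_i(\cdot,\cdot,J_i)$ by $(A_3)$. Let $j\in\{i+1,\ell_i\}$. If $J_j\ge J_i$, then $\tilde J_j-\tilde J_i\ge J_j-J_i$. If $J_j<J_i$, admissibility forces both positions to lie in $[-R_2,0]$, and the two differences are equal. As $J_j>-R$, \eqref{mid} gives $W_j-W_i\ge(J_j-J_i)\wedge\emax$ in either case. The inequality follows from \eqref{tildeJ}.

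\emph{Step 4: the case $J_i\le-R$ or $J_i>0$.} Let $k=0$ in the first situation and $k=T_i$ in the second. Then $W_i=\mu(\tilde J_i,\tilde Y^k_i)$, and $W_i\le-R$ or $W_i>0$ respectively. We must show that $\dot W_i\le V^k_i(W_{i^+}-W_i)$. Put
$$
h=(J_{i^+}-J_i)\wedge\emax,\qquad h'=(Y^k_{i^+}-Y^k_i)\wedge\emax,\qquad\kappa=\kappa(\tilde J_i-\tilde Y_i^k),
$$
with $\kappa=1$ and $h'=\emax$ if $Y^k_i=+\infty$. Both $h$ and $h'$ are at least $\Delta_i$. The map $\Phi$ has slope $1+\eta$ on $[J_i,J_i+h]$, so $\tilde J_{i^+}\ge\tilde J_i+h+\eta\Delta_{\min}$. By \eqref{mu},
$$
\mu(\tilde J_{i^+},\tilde Y^k_{i^+})-W_i\ge\kappa h+(1-\kappa)h' .
$$
If $k\ge1$, the first term is $W_{i^+}$. If $k=0$, then $W_{i+1}\ge\mu(\tilde J_{i+1},\tilde Y^0_{i+1})\wedge\emax$ by \eqref{mid}, while $W_i\le0$. In both cases $W_{i^+}-W_i\ge\kappa h+(1-\kappa)h'$. By \eqref{tildeJ} and concavity,
\[
\dot W_i\le\kappa V^k_i(h)+(1-\kappa)V^k_i(h')\le V^k_i(W_{i^+}-W_i).\qedhere
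\]
\end{proof}

\subsection{Almost additivity}

\begin{Proposition}\label{prop.add}
Let $m\le n\le p$ with $S=p-m\ge1$, let $\delta\in(0,1/2]$, and set $L=\delta S+B_\delta\sqrt S+\Xi_{\mathcal F_\delta}(m,p)$. Then
$$
\tau(m,p)\ge S/q-CL,\qquad\qquad \tau(m,p)\le\tau(m,n)+\tau(n,p)+CL .
$$
\end{Proposition}

\begin{proof}
Multiplying $L$ by a constant, we may assume that Lemma \ref{lem.glue} applies.

\emph{Step 1: the capacity of the roads.} Let $m\le i\le j\le p$. Suppose that, in some admissible solution, all the vehicles of $I^k\cap[i,j]$ pass during $[s,t]$ through the point $-R$ (if $k=0$) or $0$ (if $k\ge1$). Then
\be\label{cap}
j-i\le q^k(t-s)+CL .
\ee
This is trivial if $q^k(t-s)\ge S$. Otherwise it follows from Lemma \ref{lem.obs} with $c=0$, since $\delta S\le L$ and $B_\delta^2S/L\le L$.

If all the vehicles of $[i,j]$ pass through $-R$ during $[s,t]$, then \eqref{cap} holds for every $k$. Indeed, let $k\ge1$. By Lemma \ref{lem.order}, only the first $C$ elements of $I^k\cap[i,j]$ can still be in $[-R,0]$ at time $t$. By the bound on $\Xi$, they are discarded by increasing $i$ by $CL$. Applying this to $J^l$, we get
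\be\label{captau}
\tau(i,l)-\tau(j,l)\ge(j-i)/q^k-CL\qquad(m\le i\le j\le l\le p,\quad0\le k\le K).
\ee
In particular, the first assertion holds.

From now on $U=J^p$ and $\bar t=\tau(n,p)$. We use the $k$-subsolutions
$$
X^k_i(t)=v^kt+\sum_{j=n}^{i-1}G^k_{Z_j}(v^k)\quad(i\le p),\qquad X^k_i\equiv+\infty\quad(i>p),
$$
where $\sum_{j=n}^{i-1}=-\sum_{j=i}^{n-1}$ if $i<n$. They satisfy
\be\label{flat}
X^k_i(t)=v^k\big(t+(i-n)/q^k\big)+O(L)\qquad(m\le i\le p).
\ee

\emph{Step 2: the incoming road at time $\bar t$.} Let $Y_i(t)=X^0_i(t-\bar t)-C_1L$. If $C_1$ is large, \eqref{captau} and \eqref{flat} give $Y_i(\tau(i,p))\le-R-\emax$ for $n\le i\le p$. Also $Y_i(\bar t)\le-R-\emax$ for $i\le n$. Hence, for $t\le\bar t$, the inequality $Y_i(t)>-R-\emax$ implies $U_i(t)\ge-R$. Moreover $Y_p(0)\le-R$ and the gaps of $Y$ are at least $\Delta_i$, so $Y(0)\le U(0)$. Lemma \ref{lem.comp}(ii) yields
\be\label{up}
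U_i(\bar t)\ge X^0_i(0)-C_1L\qquad(m\le i\le n).
\ee

\emph{Step 3: the junction clears in time $O(L)$.} For $i\in[m,p]$ let $s_i$ be the last time at which $U_i\le0$. Fix $i$ and let $k=T_i$. For $j\in I^k\cap[i,p]$, \eqref{cap} gives $s_j\le s_i-(j-i)/q^k+CL$. So, for a large $C'$, the $k$-subsolution $Y_j=X^k_j-X^k_i(s_i)-C'L$ satisfies $Y_j(s_j)\le0$ for these $j$. By Lemma \ref{lem.comp}(iii), applied to the labels $j\ge i$,
\be\label{leave}
U_i(t)\ge v^k(t-s_i)-CL\qquad\text{for }t\ge s_i .
\ee
We deduce that, for $i\in[m,p]$ and $t\ge0$,
\be\label{clear}
U_i(t)\ge-R-1\quad\Longrightarrow\quad s_j\le t+CL\ \text{ for all }j\in[i,p].
\ee
Indeed, all these vehicles are in $[-R-1,+\infty)$ at time $t$, and at most $C$ of them are in $[-R-1,0]$. Treat the latter in decreasing order of labels. Suppose that $s_l\le t'$ for all $l\in(j,p]$, where $t'\ge t$. By \eqref{leave}, all the vehicles $l>j$ are beyond $\emax$ after time $t'+CL$. From then on, vehicle $j$ has speed at least $v_{\min}$ until it passes $0$. Thus $s_j\le t'+CL+(R+1)/v_{\min}$. After at most $C$ such steps we obtain \eqref{clear}.

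\emph{Step 4: the outgoing roads.} By \eqref{clear}, $s_j\le\bar t+CL$ for all $j\in[n,p]$. Fix such a $j$ and let $k=T_j$. Inequality \eqref{cap}, for the labels $[n,j]$ and the times $[s_j,\bar t+CL]$, gives $s_j\le\bar t-(j-n)/q^k+CL$. By \eqref{leave} and \eqref{flat}, for a large $C_2$,
\be\label{down}
U_j(\bar t+C_2L)\ge X^{T_j}_j(0)+2L\qquad(j>n).
\ee

\emph{Step 5: conclusion.} We apply Lemma \ref{lem.glue} to $U(\bar t+C_2L+\cdot)$, with $\sigma=C_3L$ and
$$
Y^k=X^k+2L\quad(k\ge1),\qquad Y^0_i=X^0_i-C_1L\quad(i\le n),\qquad Y^0_i\equiv+\infty\quad(i>n).
$$
The initial inequalities follow from \eqref{up} and \eqref{down}. Condition \eqref{ahead} is clear for $i>n$. For $m\le i\le n$, \eqref{captau} gives $t_i\ge(n-i)/q^k+(C_3-C)L$, so \eqref{ahead} follows from \eqref{flat} if $C_3$ is large. Therefore $U_m(\bar t+C_2L+t_m)\ge-R-1$. Since $\eta\tau(m,n)\le CS/L\le CL$, \eqref{clear} gives
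\[
\tau(m,p)\le s_m\le\bar t+\tau(m,n)+CL.\qedhere
\]
\end{proof}

\subsection{Convergence of the discharge time}

Let
$$
\Theta(S)=\max_{-S\le m\le n\le S}\big|\tau(m,n)-(n-m)/\lambda\big| .
$$

\begin{Lemma}\label{lem.erg}
We have $0<\lambda\le q$, and $\Theta(S)=o(S)$ almost surely.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem.super}, $\tau$ is stationary and superadditive with linear bounds, and $0<\lambda<\infty$. Kingman's theorem \cite{K}, applied to the shift and to its inverse, shows that $\tau(0,n)/n$ and $\tau(-n,0)/n$ tend almost surely to $1/\lambda$. Now use Proposition \ref{prop.add} with $\delta=1/j$, letting $S\to\infty$ and then $j\to\infty$. Its first inequality gives $\lambda\le q$. The second shows that, almost surely,
$$
\Gamma(m,n,p):=\tau(m,p)-\tau(m,n)-\tau(n,p)\ge0
$$
is $o(S)$ uniformly for $-S\le m\le n\le p\le S$. Up to such a term, $\tau(m,n)$ equals $\tau(0,n)-\tau(0,m)$, or $\tau(m,0)+\tau(0,n)$, or $\tau(m,0)-\tau(n,0)$, according to the signs of $m$ and $n$. The result follows.
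\end{proof}

We use the sub-Gaussian norm $\|X\|_{\psi_2}=\inf\{s>0:\E[e^{X^2/s^2}]\le2\}$. Recall from \cite[Sections 2.5--2.6]{V} that $\E|X|$ and $\|X-\E X\|_{\psi_2}$ are at most $C\|X\|_{\psi_2}$, and that $\|\sum X_i\|^2_{\psi_2}\le C\sum\|X_i\|^2_{\psi_2}$ for independent centered variables.

\begin{Lemma}\label{lem.iid}
If $\mathcal Z$ is finite and the $Z_i$ are independent, then \eqref{bias} holds and
$$
\|\tau(0,n)-n/\lambda\|_{\psi_2}\le C\sqrt n\,\log(2n).
$$
\end{Lemma}

\begin{proof}
Take $\delta=1/(2\sqrt{p-m})$ in Proposition \ref{prop.add}. The family $\mathcal F_\delta$ consists of at most $C$ functions bounded by $C$, so Hoeffding's maximal inequality gives $\|\Xi_{\mathcal F_\delta}(m,p)\|_{\psi_2}\le C\sqrt{p-m}$. Hence
\be\label{Gamma}
\|\Gamma(m,n,p)\|_{\psi_2}\le C\sqrt{p-m}.
\ee
The numbers $u_j=2^{-j}\E[\tau(0,2^j)]$ tend to $1/\lambda$, and $0\le u_{j+1}-u_j\le C2^{-j/2}$ by \eqref{Gamma}. This proves \eqref{bias} for $n=2^j$. Next, repeated bisection gives
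$$
\tau(0,2^j)=\sum_{i=0}^{2^j-1}\tau(i,i+1)+\sum_{l=1}^j\ \sum_{i=0}^{2^{j-l}-1}\Gamma\big(i2^l,\,i2^l+2^{l-1},\,(i+1)2^l\big).
$$
In each sum over $i$, the terms with even $i$ are independent, and so are those with odd $i$. After centering, each of these $j+1$ sums therefore has norm at most $C2^{j/2}$. This proves the lemma for $n=2^j$.

For general $n$, split $[0,n]$ according to the binary expansion of $n$, removing the largest block first. By \eqref{Gamma}, removing a block of length $2^j$ creates an error of norm at most $C2^{j/2}$. Summing over the blocks gives both estimates. The lower bound in \eqref{bias} is part of the definition of $\lambda$.
\end{proof}

\section{Homogenization and error estimates}\label{sec.hom}

\subsection{A deterministic estimate}

We first describe the limit by a control formula, of the kind used in \cite{IMZ,IM}. A \emph{path} starts at time $0$ and consists of finitely many segments, each contained in one branch. A segment in $\mathcal R^k$ with displacement $x$ and duration $t\ge0$ costs $D^k(x,t)$, except that a rest at the vertex costs $\lambda t$. The next lemma is proved in Appendix \ref{app.rep}.

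\begin{Lemma}\label{lem.rep}
Let $\nu_0\in\mathcal L$ and $0<\lambda\le q$. Let $\nu(x,k,t)$ be the infimum, over the paths reaching $(x,k)$ at time $t$, of the cost plus the value of $\nu_0$ at the starting point. The infimum is attained by a path with at most three segments, all with speed in $[-c_0,c_0]$. The function $\nu$ is the unique Lipschitz viscosity solution of \eqref{HJ} with $\bar A=-\lambda$ which stays in $\mathcal L$.
\end{Lemma}

We write $\gamma(t)$ for the value of $\nu$ at the vertex. By definition, for $x,y$ in the branch $k$ and $0\le s\le t$,
\begin{gather}
\nu(x,k,t)\le\nu(y,k,s)+D^k(x-y,t-s),\label{dpp}\\
\gamma(t)\le\nu_0(y,k)+D^k(-y,s)+\lambda(t-s).\label{dpp0}
\end{gather}
Both theorems follow from the next statement, which is written in microscopic variables.

\begin{Proposition}\label{prop.det}
There are constants $C_0$ and $C$ with the following property. Let $U$ be the solution issued from an initial configuration, and let $\nu$ be the solution of \eqref{HJ} with $\bar A=-\lambda$ and $\nu_0\in\mathcal L$. For $S\ge1$ and $\delta\in(0,1/2]$ set
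$$
L=\sup_{(x,k)\in\mathcal R,\ |x|\le r_0S}|N^k(x,0)-\nu_0(x,k)|+\delta S+B_\delta\sqrt S+\frac{|\log\delta|}\delta+\Xi_{\mathcal F'_\delta}(-C_0S,C_0S)+\Theta(C_0S).
$$
Then $|N^k(x,t)-\nu(x,k,t)|\le CL$ for $(x,k)\in\mathcal R$, $|x|\le S$ and $0\le t\le S$.
\end{Proposition}

The proof occupies the next two subsections. We may assume that $L/S$ is smaller than any given constant, since otherwise the result follows from \eqref{lip} and the Lipschitz continuity of $\nu$. Then $\delta$ is small, and $L\ge\sqrt S$ is large. By \eqref{lip}, the counts and the threshold labels which occur below are bounded by a multiple of $S$ that does not depend on $C_0$. We choose $C_0$ so that they are at most $C_0S/2$ in absolute value.

By the bound on $\Xi$,
\be\label{dict}
\frac1{\pi^k}\sum_{i\in I^k}\big(\1_{\{i>y\}}-\1_{\{i>0\}}\big)=-y+O(L)\qquad\text{for }|y|\le C_0S .
\ee
Upper sets of $I^k$ are nested. So an upper set with count $N$, in the sense of \eqref{count}, contains all labels of $I^k$ above $-N+CL$ and none below $-N-CL$. Set $\theta(t)=N^0(-R,t)$. Then $U_i(t)>-R$ exactly when $i>-\theta(t)$, and \eqref{lip} and \eqref{dict} give
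\be\label{vertex}
N^k(0,t)=\theta(t)+O(L)\qquad(0\le k\le K,\ 0\le t\le S).
\ee

\subsection{The upper bound}

Consider a segment from $(y,s)$ to $(x,t)$ in the branch $k$, with speed $c\in[-c_0,c_0]$, $|x|,|y|\le r_0S$ and $0\le s<t\le S$. We claim that
\be\label{Uroad}
N^k(x,t)\le N^k(y,s)+D^k(x-y,t-s)+CL .
\ee
If $k=0$ we translate the segment by $-R$, which changes the counts by $O(1)$. Among the points of $\delta\Z\cap[-c_0,\bar v^k)$ between $0$ and $c$, let $c'$ be the closest to $c$. Then $c'\le c+\delta$ and $\Lambda^k(c')\le\Lambda^k(c)+C\delta$. An observer leaving $(y,s)$ with speed $c'$ stays on the road and reaches, at time $t$, a point $x'\le x+L$. It is overtaken by all the vehicles of $I^k$ with labels in $[-N^k(x',t)+CL,\,-N^k(y,s)-CL]$. Lemma \ref{lem.obs} gives
$$
N^k(x',t)-N^k(y,s)\le\Lambda^k(c)(t-s)+CL .
$$
Since $N^k(x,t)\le N^k(x',t)+CL$, this proves \eqref{Uroad}.

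Next let $0\le s\le t\le S$, $n=-\theta(s)$ and $m=-\theta(t)$. By admissibility $U(s)\le J^n(0)$. If $m<n$, comparison gives $J^n_{m+1}(t-s)\ge U_{m+1}(t)>-R$, so that $\tau(m+1,n)\le t-s$. By the bound on $\Theta$,
\be\label{Ujunc}
\theta(t)\le\theta(s)+\lambda(t-s)+CL .
\ee
Applying \eqref{vertex}, \eqref{Uroad} and \eqref{Ujunc} along the optimal path of Lemma \ref{lem.rep}, we obtain $N^k(x,t)\le\nu(x,k,t)+CL$ for $|x|\le S$ and $t\le S$.

\subsection{The lower bound}

We first realize a minimum of affine solutions by a $k$-subsolution. We denote by $N^k[Y]$ the count \eqref{count} with $Y$ in place of $U$.

\begin{Lemma}\label{lem.cone}
Let $(x_0,k)\in\mathcal R$ with $|x_0|\le S$, let $t_0\in[0,S]$ and $\alpha=\nu(x_0,k,t_0)$. Let $P\subset[0,\rho^k_*]$ be compact and contain $\rho^k_*$. Set
$$
\phi_\rho(x,t)=\alpha+(t-t_0)f^k(\rho)-\rho(x-x_0),\qquad\phi=\min_{\rho\in P}\phi_\rho,
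$$
and assume that $\phi(\cdot,0)\le\nu_0$ on $\mathcal R^k$. There is a constant $C_1$ such that, for every $h\in[C_1L,S]$, some $k$-subsolution $Y$ satisfies:
\begin{itemize}
\item[(i)] $N^k[Y]=\phi-h+O(L)$ on $[-r_0S,r_0S]\times[0,S]$;
\item[(ii)] if $k=0$, then $U_i(0)\ge Y_i(0)\wedge(-R)$ whenever $Y_i(0)>-r_0S$;
\item[(iii)] if $k\ge1$, then $U_i(0)\ge Y_i(0)$ whenever $Y_i(0)>0$.
\end{itemize}
\end{Lemma}

\begin{proof}
Let $P'$ be the set of points of $\mathcal P^k_\delta$ within distance $\delta\rho^k_*$ of $P$. It contains $\rho_*^k$. For $\rho\in P'$ put $v_\rho=w^k(1/\rho)$ and
$$
X^\rho_i(t)=x_0+v_\rho(t-t_0)+\frac{i+\alpha-h}\rho+\sum_{j=0}^{i-1}\big(G^k_{Z_j}(v_\rho)-g^k(v_\rho)\big).
$$
Since $1/\rho\ge g^k(v_\rho)$, this is nondecreasing in $i\in\Z$, and $X^\rho_{i^+}-X^\rho_i\ge G^k_{Z_i}(v_\rho)$ for $i\in I^k$. For $\rho=\rho^k_*$ the gap is exactly $\Delta_i$. For $|i|\le C_0S$ we have $\rho\,(X^\rho_i(t)-x)=i+\phi_\rho(x,t)-h+O(L)$. So \eqref{dict} gives
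\be\label{Xrho}
N^k[X^\rho]=\phi_\rho-h+O(L)\qquad\text{on }[-2r_0S,2r_0S]\times[0,S].
\ee
Let $\vartheta=1-\delta\emax\in(0,1)$ and
$$
Y_i(t)=-\frac1\delta\log\sum_{\rho\in P'}e^{-\delta X^\rho_i(\vartheta t)} .
$$
Fix $i\in I^k$ and $t$. The weights $\kappa_\rho=e^{\delta(Y_i(t)-X^\rho_i(\vartheta t))}$ sum to $1$. With $e_\rho=G^k_{Z_i}(v_\rho)-\Delta_i\in[0,\emax]$,
$$
Y_{i^+}-Y_i-\Delta_i\ge-\frac1\delta\log\sum_\rho\kappa_\rho e^{-\delta e_\rho}\ge\frac1\delta\sum_\rho\kappa_\rho\big(1-e^{-\delta e_\rho}\big)\ge\vartheta\sum_\rho\kappa_\rho e_\rho\ge0 .
$$
As $V^k_i$ is concave and $V^k_i(\Delta_i)=0$, we get $V^k_i(Y_{i^+}-Y_i)\ge\vartheta\sum_\rho\kappa_\rho v_\rho=\dot Y_i$. So $Y$ is a $k$-subsolution. Moreover,
$$
0\le\min_{\rho\in P'}X^\rho_i(\vartheta t)-Y_i(t)\le\delta^{-1}\log\lceil1/\delta\rceil\le CL .
$$
The count of a minimum is the minimum of the counts. Replacing $\vartheta t$ by $t$ and $P'$ by $P$ changes $\min\phi_\rho$ by $O(\delta S)$. Thus (i) follows from \eqref{Xrho}.

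If $C_1$ is large, (i) gives $N^k[Y](x,0)\le N^k(x,0)$ on $\mathcal R^k$ for $|x|\le r_0S$. By Lemma \ref{lem.order}(i),
\be\label{impl}
Y_i(0)>x\quad\Longrightarrow\quad U_i(0)>x
\ee
for $x\in[-r_0S,-R]$ if $k=0$, and for $x\in[0,r_0S]$ if $k\ge1$. This proves (ii), and also (iii) when $Y_i(0)\le r_0S$.

Finally let $k\ge1$ and $X^*=X^{\rho^k_*}$. For $x\in[(1+c_0)S,r_0S]$ we have $x-x_0\ge c_0t_0$, so the minimum defining $\phi(x,0)$ is attained at $\rho^k_*$. By \eqref{Xrho}, implication \eqref{impl} holds on this interval with $X^*$ in place of $Y$. The interior of the interval contains $X^*_j(0)$ for some $j\in I^k$, and then $U_j(0)\ge X^*_j(0)>0$. By admissibility, $U_i(0)\ge X^*_i(0)\ge Y_i(0)$ for all $i\ge j$ in $I^k$. For $i<j$ we have $Y_i(0)\le X_j^*(0)\le r_0S$. This completes the proof of (iii).
\end{proof}

\begin{Lemma}\label{lem.lowvertex}
For $t_0\in[0,S]$ we have $\theta(t_0)\ge\gamma(t_0)-CL$.
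\end{Lemma}

\begin{proof}
For $0\le k\le K$ let $P^k=\{\rho:\ f^k(\rho)\le\lambda\}$ and
$$
\phi^k(x,t)=\gamma(t_0)+\min_{\rho\in P^k}\{(t-t_0)f^k(\rho)-\rho x\}.
$$
By the minimax theorem for a function which is concave in $\rho$ and affine in $s$,
$$
\min_{0\le s\le t_0}\{D^k(-y,s)+\lambda(t_0-s)\}=\max_\rho\{\rho y+t_0\,(f^k(\rho)\wedge\lambda)\}=\max_{\rho\in P^k}\{\rho y+t_0f^k(\rho)\}.
$$
The last equality holds because the middle expression is affine on the interval $\{f^k\ge\lambda\}$, whose endpoints belong to $P^k$. By \eqref{dpp0}, $\phi^k(\cdot,0)\le\nu_0$ on $\mathcal R^k$. Let $Y^k$ be given by Lemma \ref{lem.cone} with $x_0=0$ and $h=C_1L$. Since $f^k\le\lambda$ on $P^k$,
\be\label{sched}
N^k[Y^k](2L,t)\ge\gamma(t_0)-\lambda(t_0-t)-CL\qquad(0\le t\le t_0).
\ee
With constants $C_2,C_3$ to be chosen, set
$$
n=\lceil\lambda t_0-\gamma(t_0)+C_2L\rceil,\qquad m=n-\lfloor\lambda t_0-C_3L\rfloor .
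$$
If $\lambda t_0<C_3L$, then $\gamma(t_0)\le\gamma(0)+\lambda t_0\le CL$ while $\theta\ge0$, and there is nothing to prove. Otherwise $m\le n$, and we apply Lemma \ref{lem.glue} with $\sigma=0$.

For $m\le i\le n$ we have $t_i=(n-i)/\lambda+O(L)$, by the bound on $\Theta$ and because $\eta S\le CL$. Hence $t_i\le t_0$ if $C_3$ is large. By \eqref{sched},
$$
N^k[Y^k](2L,t_i)\ge-i+(C_2-C)L .
$$
If $C_2$ is large, it follows that $Y^k_j(t_i)>2L$ for all $j\ge i$ in $I^k$. As $t_n=0$, this proves \eqref{ahead} for all labels. It also shows that $Y^0_i(0)>-v_{\max}S>-r_0S$ for $i\ge m$, and that $Y^{T_i}_i(0)>0$ for $i>n$. So the initial inequalities follow from Lemma \ref{lem.cone}(ii)--(iii). We conclude that $U_m(t_0)\ge-R-1$. By \eqref{lip}, $\theta(t_0)\ge-m-C\ge\gamma(t_0)-CL$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop.det}]
Fix $(x_0,k)\in\mathcal R$ with $|x_0|\le S$, and $t_0\le S$. In Lemma \ref{lem.cone} take $P=[0,\rho^k_*]$. By \eqref{dpp}, for $t\le t_0$ and $x$ in the branch $k$,
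$$
\phi(x,t)=\nu(x_0,k,t_0)-D^k(x_0-x,t_0-t)\le\nu(x,k,t).
$$
So the lemma applies. Let $h$ be a large multiple of $L$. By Lemma \ref{lem.lowvertex} and \eqref{vertex}, for $t\le t_0$,
$$
N^k[Y](-R-\emax,t)\le\gamma(t)-h+CL\le\min\{\theta(t),N^k(0,t)\}.
$$
This gives the boundary condition of Lemma \ref{lem.comp}(ii) if $k=0$, and that of Lemma \ref{lem.comp}(iii) if $k\ge1$.

If $k\ge1$, we obtain $Y_i(t_0)\le U_i(t_0)\vee0$, and therefore $N^k(x_0,t_0)\ge N^k[Y](x_0,t_0)$. If $k=0$, we obtain $U_i(t_0)\ge Y_i(t_0)\wedge(-R)$ for the labels with $Y_i(0)>-r_0S$. These include all labels with $Y_i(t_0)>x_1:=x_0-R-1$, so $N^0(x_1,t_0)\ge N^0[Y](x_1,t_0)$. In both cases, Lemma \ref{lem.cone}(i) and \eqref{lip} give $N^k(x_0,t_0)\ge\nu(x_0,k,t_0)-CL$.
\end{proof}

\subsection{Proof of the main results}

The formula of Lemma \ref{lem.rep} is invariant under the scaling $\nu\mapsto\ep^{-1}\nu(\ep\,\cdot,k,\ep\,\cdot)$. We apply Proposition \ref{prop.det} to this rescaled solution, with $S=r/\ep$.

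\begin{proof}[Proof of Theorem \ref{thm.erg}]
By Lemma \ref{lem.erg} and Birkhoff's theorem, $0<\lambda\le q$ and, almost surely, $\Theta(S)=o(S)$ and $\Xi_{\mathcal F'_{1/j}}(-S,S)=o(S)$ for all $j\ge2$. We work on this event, which does not depend on the initial configurations.

By \eqref{lip}, $\nu_0$ is Lipschitz continuous on $\mathcal R$, and it is nonincreasing on each branch. Let $x<y$ be interior points of the branch $k$. The vehicles of $I^k$ initially in $(x/\ep,y/\ep]$ are consecutive, and their labels are of order at most $1/\ep$. The sum of their $\Delta_i$ is at most $(y-x)/\ep+\emax$. The ergodic averages of $\1_{\mathcal Z^k}$ and of $z\mapsto G^k_z(0)$ then give $g^k(0)\,(\nu_0(x,k)-\nu_0(y,k))\le y-x$. Hence $\nu_0\in\mathcal L$.

Proposition \ref{prop.det} with $\delta=1/j$ now yields
$$
\limsup_{\ep\to0}\ \sup_{|x|\le r,\ t\le r}|\nu^\ep-\nu|\le Cr/j ,
$$
where $C$ does not depend on $j$. We let $j\to\infty$.
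\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rate}]
Estimate \eqref{bias} was proved in Lemma \ref{lem.iid}. Take $\delta=1/(2\sqrt S)$, and note that $S\ge2$. The three deterministic terms in $L$ are at most $C\sqrt S\log S$. By Lemma \ref{lem.iid}, Hoeffding's inequality and a union bound, for $A\ge1$,
$$
\P\Big[\Xi_{\mathcal F'_\delta}(-C_0S,C_0S)+\Theta(C_0S)>A\sqrt S(\log S)^{3/2}\Big]\le CS^{3-A^2/C}.
$$
For $A$ large, depending on $\beta$, this is at most $S^{-\beta}\le\ep^\beta$. Outside this event, Proposition \ref{prop.det} gives the estimate for all initial data, after multiplication by $\ep$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.sharp}]
Take $U_i(0)=i\,\emax$ for $i\le0$, and $U_i(0)=\emax\,\#\{1\le j\le i:\ T_j=T_i\}$ for $i>0$. This is an initial configuration. Let $\rho^k=1/(\pi^k\emax)$ and $\nu_0(x,k)=-\rho^kx$. Then $\nu_0\in\mathcal L$ and the initial error is $O(\ep)$.

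Since $g^k(\bar v^k)\le\pi^k\emax$, we have $f^k(\rho^k)=\rho^k\bar v^k>0$. Moreover $\nu_0(y,k)+D^k(-y,s)\ge sf^k(\rho^k)$. By \eqref{gamma} below, $\gamma(1)>0$. Theorem \ref{thm.erg} shows that $\theta_\ep=\theta(1/\ep)$ satisfies $\ep\theta_\ep\to\gamma(1)$ almost surely. By \eqref{lip},
$$
N^1(0,1/\ep)-N^0(0,1/\ep)=\sum_{-\theta_\ep<i\le0}\Big(\frac{\1_{\{T_i=1\}}}{\pi^1}-1\Big)+O(1).
$$
By Anscombe's theorem \cite{An}, the central limit theorem for i.i.d.\ sums remains valid with a random number of terms, provided that its ratio to a deterministic sequence tending to infinity converges to $1$ in probability. So the right side, multiplied by $\ep^{1/2}$, converges in law to a centered Gaussian variable of variance $\gamma(1)(1-\pi^1)/\pi^1>0$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem.gauge}}\label{app.gauge}

We omit the index $k$ from the functions. For $M\ge1$, $z\in\mathcal Z^k$ and $v\in\R$, let
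$$
G_{z,M}(v)=\min_{0\le u\le V_z(\emax)}\big\{G_z(u)+M(v-u)_+^2\big\}\ge\Delta_{\min},
$$
and set $G_{z,M}=0$ outside $\mathcal Z^k$. These functions are convex, nondecreasing and $C^1$. They and their derivatives are bounded locally in $v$, uniformly in $z$. The mean $g_M=\E[G_{Z_0,M}]$ is thus $C^1$ and positive, and it grows quadratically at $+\infty$. Hence $d_M=\max_v(v-c)/g_M(v)$ is positive and attained at some $v_M$, where $d_M\,g_M'(v_M)=1$. Set
$$
b(z)=d_M\,G_{z,M}'(v_M),\qquad a(z)=G_{z,M}(v_M)-b(z)\,g_M(v_M).
$$
These functions are bounded, $b\ge0$, $\E[b(Z_0)]=1$ and $\E[a(Z_0)]=0$. For $z\in\mathcal Z^k$, $e\ge\Delta_z$ and $u=V_z(e)$, convexity gives
$$
e\ge G_z(u)\ge G_{z,M}(u)\ge G_{z,M}(v_M)+\frac{b(z)}{d_M}(u-v_M)=a(z)+\frac{b(z)}{d_M}(u-c).
$$
This is \eqref{gauge} with $d=d_M$.

As $M\to\infty$, $g_M(v)$ increases to $g(v_+)$ if $v\le\bar v$, and to $+\infty$ if $v>\bar v$. The ratios $(v-c)/g_M(v)$ are continuous on the compact set $[c,+\infty]$ and nonincreasing in $M$. So their maxima converge to the maximum of their limit:
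$$
\lim_{M\to\infty}d_M=\max_{c\le v\le\bar v}\frac{v-c}{g(v_+)}\le\Lambda(c).
$$
For the inequality, take $\rho=1/g(v_+)$ in \eqref{defD}. It remains to choose $M$ large.

If $\mathcal Z$ is finite, let $p_0=\min_z\P[Z_0=z]$. Then $b\le1/p_0$. Taking $e=\emax$ in \eqref{gauge} and using $c<\bar v$, we get $a\le\emax$. Since $a$ has mean zero, $|a|\le\emax/p_0$.\qed

\subsection{Proof of Lemma \ref{lem.rep}}\label{app.rep}

\emph{Optimal paths.} The function $D^k$ is subadditive and nondecreasing in time, and $D^k(0,t)=q^kt\ge\lambda t$. So the part of a path between its first and last visits to the vertex can be replaced by a rest, and each remaining part by one segment, without increasing the cost. Consequently,
\begin{gather}
\gamma(t)=\inf\big\{\nu_0(y,k)+D^k(-y,s)+\lambda(t-s):\ (y,k)\in\mathcal R,\ 0\le s\le t\big\},\label{gamma}\\
\nu(x,k,t)=\min\Big\{\inf_{(y,k)\in\mathcal R^k}\big[\nu_0(y,k)+D^k(x-y,t)\big],\ \inf_{0\le s\le t}\big[\gamma(s)+D^k(x,t-s)\big]\Big\}.\notag
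\end{gather}
Both $\gamma$ and $\nu$ are nondecreasing in time.

We have $D^k(x,t)=0$ for $x\ge c_0t$, and $D^k(x,t)=-\rho^k_*x$ for $x\le-c_0t$. So a final segment which leaves the vertex faster than $c_0$ can be started earlier at no extra cost, until it has speed $\pm c_0$ or starts at time $0$. Since $\nu_0\in\mathcal L$, an initial segment faster than $c_0$ can be slowed down at no extra cost by moving its starting point. Compactness then gives the optimal path. In particular $\nu(\cdot,\cdot,0)=\nu_0$. By \eqref{dpp}, $\nu$ stays in $\mathcal L$ and $0\le\partial_t\nu\le q^k$ on $\mathcal R^k$.

\emph{The equation.} Let $\hat H^k(p)=\max_{|c|\le c_0}\{pc-\Lambda^k(c)\}$. By convex duality, $\hat H^k=H^k$ on $[-\rho^k_*,0]$, and outside this interval $\hat H^k$ is $c_0$ times the distance to it. The monotone minorants $\hat H^{k,+}$ and $\hat H^{k,-}$ are obtained by restricting the maximum to $c\ge0$ and to $c\le0$.

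Let a test function $\varphi$ touch $\nu$ from above. By \eqref{dpp}, $\partial_t\varphi+c\,\partial_x\varphi-\Lambda^k(c)\le0$ for every speed $c$ with which the contact point can be reached within $\mathcal R^k$. At the vertex these speeds are $c\ge0$ for $k=0$ and $c\le0$ for $k\ge1$, and resting gives $\partial_t\varphi-\lambda\le0$ as well. If $\varphi$ touches $\nu$ from below, the last segment of an optimal path gives the reverse of one of these inequalities. So $\nu$ solves \eqref{HJ} with $\hat H^k$ in place of $H^k$. The comparison principle \cite[Theorem 1.5]{IM} holds for continuous, quasi-convex, coercive Hamiltonians, uniformly continuous initial data, and solutions with at most linear growth. It gives uniqueness for this problem.

It remains to check that the problems with $H^k$ and with $\hat H^k$ have the same Lipschitz solutions staying in $\mathcal L$. Away from the vertex, the slopes of test functions lie in $[-\rho_*^k,0]$, where the Hamiltonians agree and are nonpositive. In particular such solutions are nondecreasing in time. At the vertex, the monotone minorants agree unless $\partial_0\varphi>0$, or $\partial_k\varphi<-\rho^k_*$ for some $k\ge1$. This cannot happen if $\varphi$ touches from above. If it happens when $\varphi$ touches from below, the corresponding minorants are both nonnegative and $\partial_t\varphi\ge0$, so both supersolution inequalities hold.\qed

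\end{document}
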